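# The Meissner effect and the full Ginzburg–Landau functional from BCS theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional BCS functional coupled to the magnetic field that it generates, and minimize over both the state and the field. We prove the Meissner effect: below the critical temperature, a weak constant applied field is expelled exactly, with a threshold independent of the volume. For positive definite attractive potentials this holds at every temperature $0<T<T_c$. We also prove that near $T_c$ the functional Γ-converges to the full Ginzburg–Landau functional, with the vector potential as an unknown, arbitrary flux, and any number of order parameters.

## 1. Introduction

Ginzburg–Landau (GL) theory has two unknowns, the order parameter and the magnetic field. Flux expulsion comes from their coupling. The existing rigorous derivations from BCS theory, which implement ideas of Gor'kov, have only the first unknown.

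- Frank, Hainzl, Seiringer and Solovej [FHSS] derived the GL energy for one order parameter in a prescribed field of zero flux.
- Deuchert, Hainzl and Maier [DHM1, DHM2], building on [FHL], treated prescribed regular fields of nonzero flux, again for one order parameter. As noted in [M, §1.5.4], the term that describes the Meissner effect is absent there.
- Frank and Lemm [FL] allowed several order parameters, for translation-invariant states without fields.
- Frank, Hainzl and Ou Yang [FHO] treated critical points, for one order parameter and without fields.

With a self-generated field, Chenn and Sigal [CS] constructed minimizers of prescribed flux in two dimensions. Bru and de Siqueira Pedra [BP] studied the Meissner effect in a different model, the strong-coupling BCS–Hubbard model. The classical argument in [BCS] is a linear response calculation.

This paper proves two results which, to my knowledge, are new.

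1. **The Meissner effect for global minimizers of the BCS functional** (Theorem 1). It holds at fixed temperature, uniformly in the volume, and involves no limit.
2. **The full GL theory with a self-generated field** (Theorem 2), for any degeneracy of the gap equation. The degenerate case is new even for prescribed fields.

We assume an attractive Schwartz interaction and sufficiently weak electromagnetic coupling. As in [FHSS, DHM2], samples are periodic. Unlike those papers, we include no electric potential and give no convergence rate in the GL limit.

The main difficulty is that the energy controls the magnetic field only in $L^2$. The field may be rough, and in a large sample it may be locally large. We expand the free energy in the *square* of the Bogoliubov–de Gennes operator. This gives an exact identity with a nonnegative remainder for every field. The other terms in the identity are estimated point by point in a local gauge.

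Several tools are borrowed. Line-integral phases go back to Gor'kov and were used rigorously in [N, FHL, DHM2]. The Birman–Schwinger form of the problem is used in [FHL]. The idea of controlling the centre-of-mass gradient by exchange symmetry is from [FHSS]. Comparison with the translation-invariant minimizer through its gap operator appears, without fields, in [DGHL].

## 2. Model and results

Fix $\mu>0$ and an even Schwartz function $V\ge0$ on $\mathbb R^3$, $V\not\equiv0$. The pair interaction is $-V$. Put $v=\sqrt V$ and $Q=[0,L]^3$, with $L\ge1$. Norms of periodic functions are taken over $Q$.

**Fields.** A vector potential has the form $A=\frac12B_{\rm av}\wedge x+A_{\rm per}$, where $B_{\rm av}\in\mathbb R^3$ is arbitrary and $A_{\rm per}\in H^1_{\rm loc}$ is periodic. By a gauge transformation we always arrange that $\operatorname{div}A=0$ and that the mean of $A_{\rm per}$ lies in $[0,2\pi/L]^3$. Set
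$$B=\operatorname{curl}A,\qquad \pi_A=-i\nabla+A,\qquad h=\pi_A^2-\mu,\qquad G=(\pi_A^2+1)^{-1}.$$

**States.** Let $\mathsf t_jf(x)=e^{\frac i2(B_{\rm av}\wedge Le_j)\cdot x}f(x+Le_j)$ for $j=1,2,3$. An operator on $L^2(\mathbb R^3)\oplus L^2(\mathbb R^3)$ is *periodic* if it commutes with the three operators $\mathsf t_j\oplus\bar{\mathsf t}_j$. On periodic operators and their blocks, $\operatorname{Tr}M=\operatorname{tr}(1_QM1_Q)$ is a trace. We write $\|M\|_p$ for its Schatten norms and $\|M\|$ for the operator norm.

Fix $\sigma=1$ (singlet pairing) or $\sigma=-1$ (odd pairing). A state is a periodic operator
$$\Gamma=\begin{pmatrix}\gamma&\alpha\\ \alpha^*&1-\bar\gamma\end{pmatrix},\qquad 0\le\Gamma\le1,\qquad \alpha^\top=\sigma\alpha,\qquad \operatorname{Tr}(\pi_A^2+1)\gamma<\infty .$$
The commutation relations of the $\mathsf t_j$ force $\alpha=0$ unless the flux is quantized, $L^2B_{\rm av}\in\pi\mathbb Z^3$.

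For a periodic applied field $H$, the free energy is
$$\mathcal F_H(\Gamma,A)=\operatorname{Tr}h\gamma+T\operatorname{Tr}\Gamma\ln\Gamma-\|v\alpha\|_2^2+\kappa\|B-H\|_2^2 .$$
Here $v\alpha$ has kernel $v(x-y)\alpha(x,y)$. The first three terms are the usual BCS functional. The constant $\kappa$ is inversely proportional to the squared charge, so large $\kappa$ means weak electromagnetic coupling. The free energy of the normal state is
$$\Omega(A)=-T\operatorname{Tr}\ln(1+e^{-h/T}).$$

**Critical temperature.** Let $p=-i\nabla$, $h_0=p^2-\mu$ and $k_T(x)=\tanh(x/2T)/x$. There is a unique $T_c>0$ with $\|vk_{T_c}(h_0)v\|=1$ on $L^2(\mathbb R^3)$. This is the Birman–Schwinger form of the criterion in [HHSS]. Put
$$\Lambda=1-vk_{T_c}(h_0)v\ge0,\qquad \mathcal K=\ker\Lambda,\qquad n=\dim\mathcal K<\infty .$$
Our standing assumption is that **$u(-r)=\sigma u(r)$ for all $u\in\mathcal K$**. For $u\in\mathcal K$, iterating the equation $\Lambda u=0$ shows that $vu$ is Schwartz and that $u$ is bounded and rapidly decaying.

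If $\hat V\ge0$, as for a Gaussian, the assumption holds with $\sigma=1$ and $n=1$ by the Perron–Frobenius theorem. Mollifying the shell potentials of [FL, Part III] gives examples with $n=2l+1$ for every $l$.

For $T<T_c$ and $\sigma=1$, let $\Gamma_T$ be a minimizer among translation-invariant states with $A=0$.

**Theorem 1 (Meissner effect).** *Let $\sigma=1$, and assume either*

*(a) $\hat V\ge0$ and $T_0\in(0,T_c)$ is arbitrary, or*

*(b) $n=1$ and $T_0<T_c$ is sufficiently close to $T_c$.*

*There are $\kappa_0,c,C>0$, depending only on $V,\mu,T_0$, with the following property. Let $T_0\le T<T_c$, $\kappa\ge\kappa_0$ and $L\ge1$. Let $H\in C^1$ be periodic with $\|H\|_\infty\le c(T_c-T)/\kappa$. Then, for all $(\Gamma,A)$,*
$$\mathcal F_H(\Gamma,A)\ge\mathcal F_H(\Gamma_T,0)+\frac\kappa4\Big(\|B\|_2^2-\lambda^2\|\operatorname{curl}H\|_2^2\Big),\qquad \lambda^2=\frac{C\kappa}{T_c-T}.$$
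*If $H$ is constant, the minimizers are exactly the gauge transforms of $(\Gamma_T,0)$. In particular they have $B\equiv0$.*

For nonconstant $H$, any configuration with energy at most $\mathcal F_H(\Gamma_T,0)$ satisfies $\|B\|_2\le\lambda\|\operatorname{curl}H\|_2$. So applied fields that vary on scales much larger than $\lambda$ are screened. At and above $T_c$ the field penetrates instead; see Step 1 of Section 7.

**The GL functional.** Write $\hat f(p)=\int e^{-ip\cdot r}f(r)\,dr$ and
$$\nu(p)=\frac{T_c}2\sum_{m\ge0}\Big((2m+1)^2\pi^2T_c^2+(p^2-\mu)^2\Big)^{-2}.$$
For $u\in\mathcal K$ and $Z\in\mathcal K^3$ define
$$\begin{aligned}
\mathfrak q(Z)&=\tfrac1{16}\langle r\cdot Z,\Lambda\,r\cdot Z\rangle+4\int\nu\,|p\cdot\widehat{vZ}|^2\frac{dp}{(2\pi)^3},\\
\mathfrak m(u)&=-\tfrac14\langle vu,k_{T_c}'(h_0)(r\wedge p)\,vu\rangle,\\
\mathfrak a(u)&=\tfrac1{8T_c}\langle vu,\cosh^{-2}(h_0/2T_c)\,vu\rangle,\\
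\mathfrak b(u)&=\int\nu\,|\widehat{vu}|^4\frac{dp}{(2\pi)^3},\qquad\quad
\chi=\frac1{48\pi^2}\int_{\mathbb R}\frac{ds}{1+e^{(s^2-\mu)/T_c}} .
\end{aligned}$$
A *GL configuration* consists of a vector potential $\mathbf A$ for the cell $Q_1=[0,1]^3$ and a function $\Psi\in H^1_{\rm loc}(\mathbb R^3;\mathcal K)$ with $\Psi(X+e_j)=e^{-i(\mathbf B_{\rm av}\wedge e_j)\cdot X}\Psi(X)$. With $\Pi=-i\nabla_X+2\mathbf A$, its energy is
$$\mathcal E(\Psi,\mathbf A)=\int_{Q_1}\Big(\mathfrak q(\Pi\Psi)+\mathbf B\cdot\mathfrak m(\Psi)-\vartheta\,\mathfrak a(\Psi)+\mathfrak b(\Psi)+\chi|\mathbf B|^2+\kappa|\mathbf B-\mathbf H|^2\Big)dX .$$
The constant $\chi$ describes Landau diamagnetism. The term $\mathfrak m$ couples the field to the internal angular momentum of a pair. If $n=1$, then $\mathfrak m=0$ and $\mathcal E$ is the classical, possibly anisotropic, GL functional.

Fix $\vartheta\in\mathbb R$ and a $\mathbb Z^3$-periodic $\mathbf H\in L^2_{\rm loc}$, and scale
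$$L=\varepsilon^{-1},\qquad T=T_c(1-\vartheta\varepsilon^2),\qquad A(x)=\varepsilon\mathbf A(\varepsilon x),\qquad H(x)=\varepsilon^2\mathbf H(\varepsilon x).$$
Put $\mathfrak H=L^2(Q_1\times\mathbb R^3)$ and
$$\mathcal E_\varepsilon(\Gamma,\mathbf A)=\frac{\mathcal F_H(\Gamma,A)-\Omega(0)}\varepsilon,\qquad \Psi[\Gamma](X,r)=-\frac2\varepsilon\,v(r)\,\alpha\Big(\frac X\varepsilon+r,\frac X\varepsilon\Big).$$

**Theorem 2 (full GL theory).** *Let $n$ and $\sigma$ be arbitrary. There is $\kappa_0=\kappa_0(V,\mu)$ such that the following holds for $\kappa\ge\kappa_0$ as $\varepsilon\to0$.*

*(i) Suppose $\mathcal E_\varepsilon(\Gamma_\varepsilon,\mathbf A_\varepsilon)$ is bounded above. Then there is a GL configuration $(\Psi,\mathbf A)$ such that, along a subsequence, $\mathbf A_\varepsilon\rightharpoonup\mathbf A$ in $H^1_{\rm loc}$, $\Psi[\Gamma_\varepsilon]\to\Psi$ in $\mathfrak H$, and*
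$$\mathcal E_\varepsilon(\Gamma_\varepsilon,\mathbf A_\varepsilon)\ge\mathcal E(\Psi,\mathbf A)+\tfrac\kappa2\|\mathbf B_\varepsilon-\mathbf B\|_2^2+o(1).$$

*(ii) Every GL configuration is such a limit of a sequence with $\mathcal E_\varepsilon(\Gamma_\varepsilon,\mathbf A_\varepsilon)\to\mathcal E(\Psi,\mathbf A)$. If $\mathbf A$ is smooth, one can take $\mathbf A_\varepsilon=\mathbf A$.*

*Consequently $\inf\mathcal E_\varepsilon\to\min\mathcal E$. Along subsequences, the order parameters and magnetic fields of almost minimizers converge strongly in $L^2$ to those of a GL minimizer.*

For a prescribed smooth $\mathbf A$ the field energy is a constant, so the theorem gives multi-component GL theory in an external magnetic field with no condition on $\kappa$.

**Corollary 3 (mixed state).** *Let $\mathbf H=\pi e_3$. Fix $\vartheta$ large, and then $\kappa$ large. For small $\varepsilon$, almost minimizers of $\mathcal E_\varepsilon$ have $\alpha\ne0$ and carry exactly one flux quantum per cell. In particular, the order $T_c-T$ of the threshold in Theorem 1 is optimal.*

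*Proof.* For large $\vartheta$, a trial configuration with $\mathbf B=\mathbf H$ gives $\min\mathcal E<0$ for every $\kappa$. So GL minimizers have $\Psi\ne0$. Since $\mathfrak q\ge0$ and $\mathfrak b(u)\ge c\|u\|^4$, we have $\mathcal E\ge\kappa\|\mathbf B-\mathbf H\|_2^2-C\|\mathbf B\|_2^2-C\vartheta^2$. For large $\kappa$, minimizers therefore satisfy $|\mathbf B_{\rm av}-\mathbf H|<\pi$. Now apply Theorem 2 and flux quantization. ∎

## 3. An exact identity

The temperature ranges over a compact subset of $(0,\infty)$. Until Section 7, constants do not depend on $L$, $A$, $\Gamma$ or $\kappa$. Sums over $\omega$ run over $\omega=(2m+1)\pi T$, $m\ge0$. Recall that
$$\cosh\frac x{2T}=\prod_\omega\Big(1+\frac{x^2}{\omega^2}\Big),\qquad k_T(x)=4T\sum_\omega\frac1{\omega^2+x^2}.\tag{1}$$

If $|M(x,y)|\le m(x-y)$ and $f$ is a periodic function, then
$$\|Mf\|_2\le\|m\|_2\|f\|_2,\qquad \|Mf\|_4^2\le\|m\|_1\|m\|_2\|f\|_4^2 .\tag{2}$$
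For the second bound, apply the Cauchy–Schwarz and Young inequalities to the kernel of $\bar fM^*Mf$. By the diamagnetic inequality, (2) applies to $G$ with $m(x)=e^{-|x|}/4\pi|x|$.

A *pair kernel* is a kernel with the periodicity and symmetry of $\alpha$ and with finite $\|\cdot\|_2$. For a pair kernel $\Delta$ let
$$I_\Delta(\Gamma)=\operatorname{Tr}h\gamma+T\operatorname{Tr}\Gamma\ln\Gamma+\operatorname{Re}\operatorname{Tr}\Delta^*\alpha,\qquad J(\Delta)=\inf_\Gamma I_\Delta(\Gamma).$$
Completing a square gives, for every pair kernel $\varphi$,
$$\mathcal F_H(\Gamma,A)=I_{v\varphi}(\Gamma)+\tfrac14\|\varphi\|_2^2-\tfrac14\|\varphi+2v\alpha\|_2^2+\kappa\|B-H\|_2^2 .\tag{3}$$

Let $D$ be a bounded self-adjoint operator that commutes with the $\mathsf t_j$ and has $\|D\|_2<\infty$. It serves as a reference gap. Define
$$\mathsf k_s=4T\sum_\omega(\omega^2+h^2+sD^2)^{-1},\qquad E(A)=\Omega(A)+\frac14\int_0^1\operatorname{Tr}D(\mathsf k_1-\mathsf k_s)D\,ds .$$
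With $\mathbb H_\Delta=\begin{pmatrix}h&\Delta\\ \Delta^*&-\bar h\end{pmatrix}$ and $\mathcal C=h\Delta-\Delta\bar h$, we have, as quadratic forms,
$$W:=\mathbb H_\Delta^2-(h^2+D^2)\oplus(\bar h^2+\bar D^2)=\begin{pmatrix}\Delta\Delta^*-D^2&\mathcal C\\ \mathcal C^*&\overline{\Delta\Delta^*-D^2}\end{pmatrix}.$$
Finally put
$$N_\omega=(\omega^2+h^2)^{-1/2},\qquad \tilde N_\omega=(1+N_\omega D^2N_\omega)^{-1/2}N_\omega,\qquad \mathbb N_\omega=\tilde N_\omega\oplus\overline{\tilde N_\omega},$$
and $Y_\omega=\mathbb N_\omega W\mathbb N_\omega^*$.

**Proposition 4.** *If $\|\Delta\|,\|D\|\le M$, then*
$$J(\Delta)=E(A)-\tfrac14\operatorname{Tr}\Delta^*\mathsf k_1\Delta+\mathcal R,\qquad \mathcal R=\frac T2\sum_\omega\operatorname{Tr}\big[Y_\omega-\ln(1+Y_\omega)\big],\tag{4}$$
*and*
$$\mathcal R\ge c_M\big(\|G(\Delta\Delta^*-D^2)G\|_2^2+\|G\mathcal C\bar G\|_2^2\big).\tag{5}$$

*Proof.* We have $1+Y_\omega=\mathbb N_\omega(\omega^2+\mathbb H_\Delta^2)\mathbb N_\omega^*$. Since $\Delta$ and $D$ are bounded, it follows that $c_M\le1+Y_\omega\le C_M$. On this range $t-\ln(1+t)$ is comparable to $t^2$. Keeping only $\omega=\pi T$ gives (5).

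Let $P=1(h\le R)$, which has finite trace, and let $\mathbb P=P\oplus\bar P$. Suppose first that $\Delta=P\Delta\bar P$ and $D=PDP$. Delete the off-diagonal blocks of $\Gamma$ with respect to the projections $\mathbb P$, $P^\perp\oplus0$ and $0\oplus\bar P^\perp$. This leaves the linear terms of $I_\Delta$ unchanged and does not decrease the entropy. The problem on $\mathbb P^\perp$ does not depend on $\Delta$.

On $\mathbb P$ the trace is finite and all operators are bounded. There the Gibbs principle gives the minimizer $(1+e^{\mathbb H_\Delta/T})^{-1}$, which has the required block form because $\Delta^\top=\sigma\Delta$. Using (1), we obtain
$$J(\Delta)-\Omega(A)=-\frac T2\sum_\omega\operatorname{Tr}\mathbb P\big[\ln(\omega^2+\mathbb H_\Delta^2)-\ln(\omega^2+\mathbb H_0^2)\big].$$
By multiplicativity of the Fuglede–Kadison determinant, each trace equals
$$\operatorname{Tr}\ln(1+Y_\omega)+2\int_0^1\operatorname{Tr}(\omega^2+h^2+sD^2)^{-1}D^2\,ds .$$
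Also $\operatorname{Tr}Y_\omega=2\operatorname{Tr}(\omega^2+h^2+D^2)^{-1}(\Delta\Delta^*-D^2)$. This proves (4) in the truncated case.

In general, apply this to $P\Delta\bar P$ and $PDP$ and let $R\to\infty$. These operators converge in $\|\cdot\|_2$ and stay bounded by $M$. The right side of (4) converges, because each $Y_\omega$ converges in $\|\cdot\|_2$ and $\|Y_\omega\|_2\le C\omega^{-1}(\|\Delta\|_2+\|D\|_2)$.

For the left side, note that $\|\alpha\|_2^2\le\operatorname{Tr}\gamma$, and hence
$$-T\operatorname{Tr}\ln(1+e^{-(h-1)/T})-\tfrac14\|\Delta\|_2^2\le J(\Delta)\le\Omega(A).$$
So $J$ is concave and locally bounded, and therefore continuous in $\|\cdot\|_2$. ∎

## 4. Local gauges for square-integrable fields

Let $w(r)=\langle r\rangle$ and $\mathcal B=L^2(\mathbb R^3,w^{-4}dr;\mathbb R^3)$. We measure the field near $y$ by
$$b(y)=\|B(y+\cdot)\|_{\mathcal B}.$$
Then $b(x)\le C\langle x-y\rangle^2b(y)$ and $\|b\|_2+\|b\|_\infty\le C\|B\|_2$.

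Let $\tilde A=(1-\nabla^2)^{-1}A\in C^1$ and $\tilde B=\operatorname{curl}\tilde A$. Then $a:=A-\tilde A=\operatorname{curl}(1-\nabla^2)^{-1}B$. Let $\Phi(x,y)$ be the line integral of $\tilde A$ along the segment from $y$ to $x$. Define the unitary operator
$$(U_yf)(r)=e^{i\Phi(y+r,y)}f(y+r).$$
For an operator $O$ write $O_y=U_yOU_y^*$. For a kernel $M$ define its *symbol* by $M^y=U_yM(\cdot,y)$. Then
$$(OM)^y=O_yM^y,\qquad \|M\|_2^2=\int_Q\|M^y\|^2dy,\qquad (M^\top)^y(r)=e^{2i\Phi(y+r,y)}M^{y+r}(-r).\tag{6}$$

Moreover $h_y=(p+A_y)^2-\mu$, where
$$A_y(r)=a(y+r)+\int_0^1s\,\tilde B(y+sr)\wedge r\,ds .$$
This is a linear function of $B(y+\cdot)$, defined on all of $\mathcal B$. The Yukawa kernel lies in $L^2$, its gradient lies in $L^{4/3}$, and both decay exponentially. So Young's inequality gives
$$|\tilde B(y+r)|\le Cw(r)^2b(y),\qquad \|w^{-4}A_y\|_4\le Cb(y).\tag{7}$$

From now on
$$D(x,y)=\rho\,e^{-i\Phi(x,y)}t(x-y),\tag{8}$$
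where $0\le\rho\le C$ and $t$ is real, even, and in a fixed bounded subset of Schwartz space. Thus $D^y=\rho t$.

**Lemma 5.**

*(a) For all $A$ and $k\geq 0$, $\|w^kG_yw^{-k}\|\le C_k$.*

*(b) If $b=b(y)\le1$, each of $G_y$, $D_y/\rho$ and $(\mathsf k_s)_y$ has a norm expansion*
$$O^{(0)}+O^{(1)}[B(y+\cdot)]+O(b^2).$$
*Here $O^{(0)}$ is the value at $A=0$. The map $O^{(1)}$ is bounded and linear on $\mathcal B$, and its values are purely imaginary self-adjoint operators.*

*(c) $|E(A)-E(0)|\le C\|B\|_2^2$. Moreover, for uniformly bounded quadratic forms $q_T$ on $\mathcal B$,*
$$\Omega(A)-\Omega(0)=\int_Qq_T(B(y+\cdot))\,dy+O\Big(\int_Qb^3\Big).$$

*Proof.* **Weighted resolvent bounds.** For $z\notin[-\mu,\infty)$, let $\mathcal H_A$ be the form domain of $h_y$, with squared norm $\|(p+A_y)f\|^2+\langle z\rangle\|f\|^2$. The resolvent $R=(h_y-z)^{-1}:\mathcal H_A^*\to\mathcal H_A$ has norm at most
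$$m(z)=\sup_{x\ge0}\frac{x+\langle z\rangle}{|x-\mu-z|}.$$
We use the Combes–Thomas argument. If $\|\nabla g\|_\infty\le1$, conjugation by $e^g$ changes $h_y$ by a form of norm at most $3\|\nabla g\|_\infty$ on $\mathcal H_A$. Take bounded truncations of $g=k\ln\langle\delta r\rangle$ with $\delta=c_k/m(z)$. It follows that $w^kRw^{-k}:\mathcal H_A^*\to\mathcal H_A$ is bounded by a polynomial in $m(z)$, uniformly in $A$. This proves (a).

**Expansion of the resolvent.** Let $b\le1$. Say that an operator $O$ has *order $j$* if for every $k\geq0$ there is $k'$ with $\|w^kOw^{-k'}\|\le C_kb^j$. Orders add under composition.

By (7) and the diamagnetic and Sobolev inequalities, $w^{-4}A_y$ maps both $\mathcal H_A$ and $\mathcal H_0$ into $L^2$ with norm at most $Cb$. Hence $w^{-4}$ maps each of $\mathcal H_A,\mathcal H_0$ boundedly into the other, and likewise for their duals. Therefore:

- $R:\mathcal H_0^*\to\mathcal H_0$ has order $0$;
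- $p\cdot A_y+A_y\cdot p:\mathcal H_0\to\mathcal H_0^*$ has order $1$;
- $A_y^2:\mathcal H_0\to\mathcal H_0^*$ has order $2$.

The resolvent identity holds on $\bigcap_kw^{-k}\mathcal H_0^*$. Iterating it gives
$$R=R^{(0)}+R^{(1)}+R^{(2)}+R^{(\ge3)}.\tag{9}$$
Here $R^{(j)}$ is a homogeneous polynomial of degree $j$ in $B(y+\cdot)$ and has order $j$. The remainder has order $3$. All constants are polynomial in $m(z)$.

Regarded as operators on $L^2$, all terms gain a factor $\langle z\rangle^{-1}$. Without that factor, the bounds hold in Hilbert–Schmidt norm. Indeed $w^{-1}:\mathcal H_0\to L^2$ and its adjoint lie in the fourth Schatten class, by the Kato–Seiler–Simon inequality.

**Proof of (b).** The kernel of $D_y/\rho$ is $e^{i\beta}t(r-r')$, where $\beta$ is the flux of $\tilde B$ through the triangle with vertices $y,y+r,y+r'$. By (7), $|\beta|\le Cb\,w(r)^3w(r')^3$. Taylor's formula gives an expansion like (9).

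For $z=i\omega$ the numbers $m(z)$ are bounded, and
$$(\omega^2+h_y^2+sD_y^2)^{-1}=R\,(1+sR^*D_y^2R)^{-1}R^* .$$
Conjugation by $\langle\delta r\rangle^k$ changes $R$, $R^*$ and $D_y$ by $O(\delta)$ in norm; for $D_y$ use Schur's test. Since $1+sR^*D_y^2R\ge1$, its inverse has order $0$. The resolvent identity then expands this inverse as in (9). The two outer factors contribute $\omega^{-2}$, so we may sum over $\omega$.

Complex conjugation replaces $B$ by $-B$ in $h_y$ and $D_y$. So the linear terms are purely imaginary.

**Proof of (c).** Take a real $\eta\in C_c^\infty$ with $\|\eta\|_2=1$, and let $f(x)=-T(x+\mu+1)^2\ln(1+e^{-x/T})$. Then
$$\Omega(A)=\int_Q\operatorname{tr}\big[\eta G_yf(h_y)G_y\eta\big]dy,\qquad \operatorname{Tr}D\mathsf k_sD=\rho^2\int_Q\langle t,(\mathsf k_s)_yt\rangle\,dy .$$
Both integrands are bounded uniformly in $A$, which handles the set where $b>1$.

Where $b\le1$, write $f(h_y)$ as a Cauchy integral over the contour at distance $T$ from $[-\mu,\infty)$. On this contour $m(z)\le C\langle z\rangle$ and $f$ decays exponentially. So $f(h_y)$ has an expansion like (9). Expand the two factors $G_y$ in Hilbert–Schmidt norm. Both integrands are even in $B$, by complex conjugation, so their linear terms vanish. ∎

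## 5. Coercivity

Given a state $\Gamma$, put $\varphi=-2v\alpha$ and $\Delta=v\varphi$. Then $\|\Delta\|\le C$, because
$$\Delta=-2(2\pi)^{-3}\int\hat V(q)\,e^{iq\cdot x}\alpha\,e^{-iq\cdot x}\,dq .$$
By (3) and (4),
$$\mathcal F_H(\Gamma,A)\ge E(A)+\frac14\int_Q\ell(y)\,dy+\mathcal R+\kappa\|B-H\|_2^2,\tag{10}$$
where $\ell(y)=\|\varphi^y\|^2-\langle v\varphi^y,(\mathsf k_1)_y\,v\varphi^y\rangle$.

The next lemma turns a bound at points of weak field into a global bound.

**Lemma 6.** *Let $\xi^y$ be an orthogonal projection of $\varphi^y$. Let $\theta\ge0$ be periodic, with $\theta(y)\le C\langle x-y\rangle^4\theta(x)$. Suppose that*
$$\ell(y)\ge c\|\xi^y\|^2-C\theta(y)\|\varphi^y\|^2\quad\text{whenever }\theta(y)\le1 .$$
*Then, with new constants,*
$$\int_Q\ell\ge c\|\xi\|_2^2+c\int_Q\min(\theta,1)\|\varphi^y\|^2dy-C\|\theta^{1/2}G^2\Delta\|_2^2 .$$

*Proof.* Let $m(y)=\|w^{-2}G_y^2\Delta^y\|^2$. For every $\delta>0$ we have $\mathsf k_1\le k_T(h)\le\delta+C_\delta G^4$. By Lemma 5(a),
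$$\|G_y^2\Delta^y\|^2\le m(y)^{1/2}\|w^2G_y^2v\varphi^y\|\le Cm(y)^{1/2}\|\varphi^y\| .$$
Hence $\ell(y)\ge\frac12\|\varphi^y\|^2-Cm(y)$ for all $y$.

Combine this bound, with weight $s=\min(1,C'\theta)$, and the hypothesis, with weight $1-s$. For $C'$ large we get
$$\ell\ge(1-s)c\|\xi^y\|^2+\tfrac s4\|\varphi^y\|^2-C\theta m .$$
Now integrate, using $\|\varphi^y\|\ge\|\xi^y\|$ and $\theta(y)w(r)^{-4}\le C\theta(y+r)$. ∎

## 6. Proof of Theorem 1

### Step 1. The reference state

We use the following facts from [HHSS]; see also [FL, §2.1]. For $T<T_c$ a translation-invariant minimizer $\Gamma_T$ exists and has $\alpha_T\ne0$. It is the Gibbs state of $\mathbb H_{\Delta_0}$, where $\Delta_0=-2V\alpha_T$.

Write $-2v\alpha_T=\rho u$ with $\rho>0$ and $\|u\|_{L^2(\mathbb R^3)}=1$, and put $t=vu$. The gap equation reads
$$u=v\mathsf k^0vu,\qquad \mathsf k^0=k_T\Big(\sqrt{h_0^2+\rho^2|\hat t(p)|^2}\Big).$$
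Since $\mathsf k^0\le C\langle p\rangle^{-2}$, iterating $t=V\mathsf k^0t$ shows that $t$ stays in a bounded subset of Schwartz space. Also $\|t\|_2\ge c$. Since $|\hat\alpha_T|\le\frac12$, we have $\|\rho\hat t\|_\infty\le C$, and hence $\rho\le C$.

The functions $u=v\mathsf k^0t$ are normalized, equicontinuous and uniformly decaying. So $|u|\ge c$ on a ball $\mathcal O$ of fixed radius at bounded distance from the origin.

We claim that $u$ can be taken real and that, uniformly in $T\in[T_0,T_c)$,
$$1-v\mathsf k^0v\ge c\,(1-|u\rangle\langle u|).\tag{11}$$

In case (a), replacing $\hat\alpha_T$ by $-|\hat\alpha_T|$ does not raise the energy. So we may assume $\hat t\ge0$. In momentum space the compact operator $(\mathsf k^0)^{1/2}V(\mathsf k^0)^{1/2}$ preserves positivity. It is irreducible because $\hat V>0$ near $0$. It has a nonnegative eigenfunction with eigenvalue $1$, so $1$ is its largest eigenvalue and is simple. The same holds at every limit point of the precompact family $(T,\rho,t)$. So the spectral gap is uniform.

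In case (b), $\|\alpha_T\|_2\to0$ as $T\uparrow T_c$, by the main theorem of [FL, Part I]. Hence $1-v\mathsf k^0v\to\Lambda$ in norm. Since $n=1$ and these operators are real, the claim follows.

Testing (11) with a unit vector in $\mathcal K$ gives $1\ge1+c(T_c-T)-C\rho^2$. Thus
$$\rho^2\ge c(T_c-T).\tag{12}$$

Define $D$ by (8). Evaluating the Gibbs state pointwise in momentum space, and using the gap equation, gives $\mathcal F_0(\Gamma_T,0)=E(0)$.

### Step 2. The excess energy

Let $\mathcal X=\mathcal F_0(\Gamma,A)-E(0)$. Decompose $\varphi^y=\psi(y)u+\xi^y$ with $\xi^y\perp u$.

Since $t$ is real, $\langle t,\mathsf k_1^{(1)}t\rangle=0$. So, where $b\le1$, Lemma 5(b) and (11) give
$$\ell\ge c\|\xi^y\|^2-Cb\|\xi^y\|\|\varphi^y\|-Cb^2\|\varphi^y\|^2\ge\tfrac c2\|\xi^y\|^2-C'b^2\|\varphi^y\|^2 .$$
Apply Lemma 6 with $\theta=b^2$. By (2), $\|bG^2\Delta\|_2\le C\|B\|_2$. Together with (5), (10) and Lemma 5(c), this shows that for $\kappa\ge\kappa_0\ge1$,
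$$\mathcal X\ge c\|\xi\|_2^2+c\|G(\Delta\Delta^*-D^2)G\|_2^2+\tfrac\kappa2\|B\|_2^2 .\tag{13}$$

Define the covariant translation $\tau_r\psi(y)=e^{2i\Phi(y+r,y)}\psi(y+r)$. Since $\varphi^\top=\varphi$ and $u$ is even, (6) gives
$$\int|u(r)|^2\,\|\tau_r\psi-\psi\|_2^2\,dr\le4\|\xi\|_2^2 .$$
Hence
$$\int_{\mathcal O}\|\tau_r\psi-\psi\|_2^2\,dr\le C\mathcal X .\tag{14}$$

The function $d(r)=\big\||\psi|(\cdot+r)-|\psi|\big\|_2$ is even and subadditive, and $\int_{\mathcal O}d^2\le C\mathcal X$. For small $r$, average $d(r)\le d(r+r')+d(r')$ over $r'$ in a smaller concentric ball. Subadditivity then gives, for all $r$,
$$d(r)^2\le Cw(r)^2\mathcal X .\tag{15}$$

### Step 3. The order parameter is rarely small

We show that, for a small fixed $\delta>0$,
$$\big|\{y\in Q:|\psi(y)|\le\delta\rho\}\big|\le C\rho^{-4}\mathcal X .\tag{16}$$
By (13), the set where $b>\delta$ has measure at most $C_\delta\mathcal X$. So it suffices to treat the periodic set $Z=\{|\psi|\le\delta\rho,\ b\le\delta\}$. Let $|Z|$ be its measure in $Q$, and put $M=GD1_Z$.

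By Hölder's inequality, (2) and (13),
$$\|DM\|_2^2-\|\Delta^*M\|_2^2\le\|D1_Z\|_4^2\,\|G(D^2-\Delta\Delta^*)G\|_2\le C\rho^2|Z|^{1/2}\mathcal X^{1/2}.$$
By Lemma 5(b) and the bounds on $t$, for small $\delta$,
$$\|DM\|_2^2=\rho^2\int_{Z\cap Q}\|D_yG_yt\|^2dy\ge c\rho^4|Z| .$$

Next, $\Delta=\rho^{-1}D\psi+v\xi$, where $\psi$ acts by multiplication. Lemma 5(a) gives $|(DGD)(y,z)|\le C\rho^2\langle y-z\rangle^{-3}$. Hence, by (15),
$$\|\Delta^*M\|_2^2\le C\rho^2\int_{Z\cap Q}\int\frac{|\psi(z+r)|^2}{w(r)^6}\,dr\,dz+C\rho^2\|\xi\|_2^2\le C\delta^2\rho^4|Z|+C\rho^2\mathcal X .$$
For small $\delta$ these three inequalities imply (16).

### Step 4. Flux costs energy

Let $\psi_1=\psi/\max(|\psi|,\delta\rho)$. This truncation commutes with phases and has Lipschitz constant $(\delta\rho)^{-1}$. So (14) holds for $\psi_1$, with right side $C\rho^{-2}\mathcal X$.

Choose $0\le\eta\in C_c^\infty(\mathcal O)$ with integral $1$, and set
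$$\zeta=\int\eta(r)\,\tau_r\psi_1\,dr .$$
Then $|\zeta|\le1$. With $\Pi=-i\nabla+2A$, differentiation gives
$$\Pi\zeta(x)=i\int\nabla\eta(r)\,(\tau_r\psi_1-\psi_1)(x)\,dr+2\int\eta(r)A_{x+r}(-r)\,\tau_r\psi_1(x)\,dr .$$
By (7), the last term has $L^2$ norm at most $C\|B\|_2$. Also $\|\zeta-\psi_1\|_2^2\le C\rho^{-2}\mathcal X$, and $|\psi_1|=1$ outside the set in (16). Therefore
$$\|\Pi\zeta\|_2^2\le C\rho^{-2}\mathcal X,\qquad \|1-|\zeta|^2\|_2^2\le C\rho^{-4}\mathcal X .$$

The current $j=\operatorname{Re}(\bar\zeta\,\Pi\zeta)$ is periodic. It satisfies the vorticity identity familiar from GL theory,
$$\operatorname{curl}j=2B|\zeta|^2+\operatorname{Im}\big(\overline{\Pi\zeta}\wedge\Pi\zeta\big).$$
Pair this with $H$, integrate by parts, and write $B=B|\zeta|^2+B(1-|\zeta|^2)$. We obtain
$$\Big|\int_QH\cdot B\Big|\le C\rho^{-2}\|H\|_\infty\,\mathcal X+C\rho^{-1}\|\operatorname{curl}H\|_2\,\mathcal X^{1/2}.$$
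By (12) and the assumption on $H$,
$$\mathcal F_H(\Gamma,A)-\mathcal F_H(\Gamma_T,0)=\mathcal X-2\kappa\int_QH\cdot B\ge\frac{\mathcal X}2-\frac{C\kappa^2}{T_c-T}\|\operatorname{curl}H\|_2^2 .$$
Now (13) gives the inequality of the theorem.

If $H$ is constant, the minimizers are exactly the configurations with $\mathcal X=0$. For such a configuration $B=0$, so $A$ is constant, and $\xi=0$. By (14), $\psi(y)=\psi_0e^{-2iA\cdot y}$. The identity $\Delta\Delta^*=D^2$ gives $|\psi_0|=\rho$. So $\Delta$ is a gauge transform of $\Delta_0$. Equality in (10) means that $\Gamma$ minimizes the strictly convex functional $I_\Delta$. Hence $\Gamma$ is the corresponding gauge transform of $\Gamma_T$. ∎

## 7. Proof of Theorem 2

In this section $D=0$, so $E=\Omega$ and $\mathsf k_1=k_T(h)$.

### Step 1. A priori bounds

Let $T\in[T_c/2,2T_c]$ and $(T_c-T)_+\le\tau\le1$. Let $\xi^y$ be the component of $\varphi^y$ orthogonal to $\mathcal K$. By Lemma 5(b) and the spectral gap of $\Lambda$, Lemma 6 applies with $\theta=b+\tau$. By (2) and (5),
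$$\|\theta^{1/2}G^2\Delta\|_2^2\le\|\theta^{1/2}G\|_4^2\,\|G\Delta\|_4^2\le C\|\theta\|_2\,\mathcal R^{1/2}.$$
So (10) and Lemma 5(c) give, with constants depending only on $V$ and $\mu$,
$$\mathcal F_H-\Omega(0)\ge c\|\xi\|_2^2+c\tau\|\varphi\|_2^2+\tfrac12\mathcal R+\kappa\|B-H\|_2^2-C\|B\|_2^2-C\tau^2|Q| .\tag{17}$$

*Remark.* For $T_c\le T\le2T_c$ take $\tau=0$. Let $\operatorname{div}H=0$ and let $\kappa$ be large. By (17) and Lemma 5(c), any configuration with energy at most that of the normal state with $B=H$ satisfies $\|B-H\|_2\le C\kappa^{-1/2}\|H\|_2$. So the Meissner effect ends exactly at $T_c$.

Now take a sequence as in (i) and $\tau=(1+|\vartheta|T_c)\varepsilon^2$. Bounds along the sequence may depend on $\kappa$, $\vartheta$, $\mathbf H$ and the energy bound. We regard symbols as functions of $(X,r)$ with $X=\varepsilon y$, and write
$$\varphi^y=\varepsilon F_\varepsilon(X),\qquad F_\varepsilon=\Psi_\varepsilon+\varepsilon\,\Xi_\varepsilon,\qquad \Psi_\varepsilon(X)\in\mathcal K,\quad \Xi_\varepsilon(X)\perp\mathcal K .$$
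For $\kappa\ge\kappa_0$, (17) shows that $\Psi_\varepsilon$ and $\Xi_\varepsilon$ are bounded in $\mathfrak H$, that $\mathbf B_\varepsilon$ is bounded in $L^2$, and that $\mathcal R=O(\varepsilon)$. In particular $\|b\|_\infty=O(\varepsilon^{1/2})$.

Pass to a subsequence with $\mathbf A_\varepsilon\rightharpoonup\mathbf A$ in $H^1_{\rm loc}$ and $\Xi_\varepsilon\rightharpoonup\Xi$ in $\mathfrak H$. If the flux is not quantized along a further subsequence, then $\varphi=0$ and $\Psi=0$ there, and only Step 3 is needed. So we assume that the flux is quantized, and hence eventually constant.

### Step 2. Compactness

Let $\mathsf If(r)=\sigma f(-r)$. By (6), the map $M\mapsto\sigma M^\top$ acts on symbols as the self-adjoint unitary operator
$$(\mathsf Sf)(X,r)=e^{2i\Phi_\varepsilon(X,r)}(\mathsf If)(X+\varepsilon r,r),\qquad \Phi_\varepsilon=\varepsilon\int_0^1r\cdot\tilde{\mathbf A}_\varepsilon(X+s\varepsilon r)\,ds .$$
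Here $\tilde{\mathbf A}_\varepsilon=(1-\varepsilon^2\nabla^2)^{-1}\mathbf A_\varepsilon$. This field is bounded in $L^6_{\rm loc}$, is $O(\varepsilon^{-1/2})$ in $L^\infty_{\rm loc}$, and converges to $\mathbf A$ in $L^2_{\rm loc}$. Testing with smooth compactly supported functions shows that $\mathsf S\to\mathsf I$ strongly on $\mathfrak H$. It also shows that
$$f_\varepsilon=\mathsf If_\varepsilon\to f\text{ in }\mathfrak H\quad\Longrightarrow\quad\varepsilon^{-1}(\mathsf S-1)f_\varepsilon\to ir\cdot\Pi f\ \text{ in distributions}.\tag{18}$$
The symmetry $\mathsf SF_\varepsilon=F_\varepsilon$ reads
$$\varepsilon^{-1}(\mathsf S-1)\Psi_\varepsilon=(1-\mathsf S)\,\Xi_\varepsilon .\tag{19}$$

To deduce compactness, we use the Korn-type inequality
$$\int|e^{iq\cdot r}-1|^2|u(r)|^2dr\ge c\min(q^2,1)\|u\|^2\qquad(u\in\mathcal K).\tag{20}$$
It follows from compactness of the unit sphere of $\mathcal K$. Use Taylor's formula for small $q$, the Riemann–Lebesgue lemma for large $q$, and strict positivity in between.

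Let $f=\eta\Psi_\varepsilon$, where $\eta\in C_c^\infty$ equals $1$ near $[0,2]^3$. Put
$$\mathcal N^2=\int\min(q^2,\varepsilon^{-2})\|\hat f(q)\|^2dq,$$
and split $f=f^<+f^>$ at the frequency $|q|=\varepsilon^{-1}$. By (19), $\|(\mathsf S-1)f\|_{L^2(\mathbb R^6)}\le C\varepsilon$.

The function $\mathcal A(X)=\varepsilon^{-1}\|w^{-4}\Phi_\varepsilon(X,\cdot)\|_2$ is bounded in $L^6_{\rm loc}$ and is $O(\varepsilon^{-1/2})$ in $L^\infty_{\rm loc}$. By (20), Plancherel's theorem and the Sobolev inequality,
$$\begin{aligned}
\mathcal N&\le C\varepsilon^{-1}\|e^{-2i\Phi_\varepsilon}\mathsf Sf-f\|_2\le C+C\|\mathcal Af\|_2\\
&\le C+C\|f^<\|_3+C\varepsilon^{-1/2}\|f^>\|_2\le C+C\mathcal N^{1/2}+C\varepsilon^{1/2}\mathcal N .
\end{aligned}$$
So $\mathcal N\le C$. Passing to a subsequence, we have on $Q_1$
$$F_\varepsilon=f_\varepsilon+g_\varepsilon,\qquad \|f_\varepsilon\|_{H^1(Q_1;\mathcal K)}\le C,\qquad f_\varepsilon\to\Psi\text{ in }L^4,\qquad \|g_\varepsilon\|_{\mathfrak H}\le C\varepsilon .\tag{21}$$
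The limit is $H^1$ near $[0,2]^3$ and inherits the periodicity conditions. So $(\Psi,\mathbf A)$ is a GL configuration. Moreover $\Psi[\Gamma_\varepsilon]=e^{-i\Phi_\varepsilon}F_\varepsilon\to\Psi$ in $\mathfrak H$. By (18) and (19),
$$(1-\mathsf I)\,\Xi=ir\cdot\Pi\Psi .\tag{22}$$

We record two consequences of (21). First, let $\beta(X)=\varepsilon^{-2}b(X/\varepsilon)$. Then $\|\beta\|_2\le C$ and $\|\beta\|_\infty\le C\varepsilon^{-3/2}$, so $\|\beta\|_3\le C\varepsilon^{-1/2}$. Since $f_\varepsilon$ is bounded in $L^6$,
$$\|\beta f_\varepsilon\|_{\mathfrak H}+\|\beta F_\varepsilon\|_{\mathfrak H}\le C\varepsilon^{-1/2}.\tag{23}$$
Second, $\int_K\|\varphi^y\|^2dy\le C\varepsilon$ on every unit cube $K$. Hence $\|1_{K'}\Delta1_K\|\le C\varepsilon^{1/2}\langle\operatorname{dist}(K,K')\rangle^{-4}$ for unit cubes $K,K'$. Schur's test gives
$$\|\Delta\|\le C\varepsilon^{1/2}.\tag{24}$$

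We now pass to the limit in each term of (10).

### Step 3. The normal energy

Write $\mathbf B_\varepsilon(X+\varepsilon\,\cdot)=\mathbf B(X)+d_X$ in $\mathcal B$, where $\mathbf B(X)$ is regarded as a constant field. For $g\in L^2(Q_1)$, the function $r\mapsto\int g(X)d_X(r)\,dX$ is bounded and tends to zero pointwise. Hence
$$\int_{Q_1}g(X)\,d_X\,dX\to0\quad\text{in }\mathcal B .\tag{25}$$
By continuity of translations, $\int\|d_X\|_{\mathcal B}^2\,dX\le C\|\mathbf B_\varepsilon-\mathbf B\|_2^2+o(1)$, with a universal $C$.

For a constant field, the Landau levels give
$$\frac{\Omega(A)}{|Q|}=-\frac{T|B|}{4\pi^2}\sum_{m\ge0}\int_{\mathbb R}\ln\big(1+e^{-((2m+1)|B|+s^2-\mu)/T}\big)\,ds .$$
The Euler–Maclaurin formula shows that $q_T(B)=\chi_T|B|^2$ on constant fields, where $\chi_T$ is $\chi$ with $T$ in place of $T_c$.

Expand $q_T(\mathbf B(X)+d_X)$ in Lemma 5(c). The cross term vanishes in the limit by (25), and $\int b^3=O(\varepsilon^{3/2})$. Therefore
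$$\Big|\frac{\Omega(A)-\Omega(0)}\varepsilon-\chi\|\mathbf B\|_2^2\Big|\le C(V,\mu)\|\mathbf B_\varepsilon-\mathbf B\|_2^2+o(1).\tag{26}$$
By weak convergence,
$$\kappa\|\mathbf B_\varepsilon-\mathbf H\|_2^2=\kappa\|\mathbf B-\mathbf H\|_2^2+\kappa\|\mathbf B_\varepsilon-\mathbf B\|_2^2+o(1).$$
We take $\kappa_0\ge2C(V,\mu)$, so that half of the second term absorbs the error in (26).

### Step 4. The quadratic term

By Lemma 5(b) and (23),
$$\begin{aligned}
\frac1\varepsilon\int_Q\ell={}&\langle\Xi_\varepsilon,\Lambda\Xi_\varepsilon\rangle-\varepsilon^{-2}\big\langle vF_\varepsilon,(k_T-k_{T_c})(h_0)\,vF_\varepsilon\big\rangle\\
&-\int_{Q_1}\big\langle vF_\varepsilon,\mathsf k_1^{(1)}[\mathbf B(X)+d_X]\,vF_\varepsilon\big\rangle\,dX+O(\varepsilon).
\end{aligned}$$
The second term, with its sign, tends to $-4\vartheta\int\mathfrak a(\Psi)$.

In the third term, replacing $F_\varepsilon$ by $f_\varepsilon$ costs $O(\varepsilon^{1/2})$, by (21) and (23). Since $f_\varepsilon\to\Psi$ in $L^4$, we may then replace $f_\varepsilon$ by $\Psi$. Expanding $\Psi$ in a basis of $\mathcal K$ and using (25) removes $d_X$. For a constant field, the linear perturbation of $h_0$ is $B\cdot(r\wedge p)$, which commutes with $h_0$. Hence $\mathsf k_1^{(1)}[B]=k_T'(h_0)\,B\cdot(r\wedge p)$, and the third term tends to $4\int\mathbf B\cdot\mathfrak m(\Psi)$.

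Finally, $\Lambda\ge0$ commutes with $\mathsf I$. By (22), the $\mathsf I$-odd part of $\Xi$ is $\frac i2r\cdot\Pi\Psi$. Weak lower semicontinuity gives
$$\liminf\frac1{4\varepsilon}\int_Q\ell\ge\int_{Q_1}\Big(\tfrac1{16}\langle r\cdot\Pi\Psi,\Lambda\,r\cdot\Pi\Psi\rangle-\vartheta\,\mathfrak a(\Psi)+\mathbf B\cdot\mathfrak m(\Psi)\Big).\tag{27}$$

### Step 5. The remainder

By (24), $\sup_\omega\|Y_\omega\|\to0$. Therefore
$$\mathcal R=(1+o(1))\,\frac T2\sum_\omega\Big(\|N_\omega\mathcal C\bar N_\omega\|_2^2+\|N_\omega\Delta\|_4^4\Big).\tag{28}$$
Fix one term of this sum. In the limits below, $\omega$ is evaluated at $T_c$. Let $G_0=(p^2+1)^{-1}$. Since $\sup_y\|G_y-G_0\|\to0$, continuous functions of $G_y$ converge in norm, uniformly in $y$.

**The commutator term.** We have $G\mathcal C\bar G=\Delta\bar G-G\Delta$. So its symbol is $\mathsf S-1$ applied to the symbol of $G\Delta$. By Lemma 5(b) and (23), $\varepsilon^{-2}$ times this symbol equals
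$$\varepsilon^{-1}(\mathsf S-1)G_0v\Psi_\varepsilon+(\mathsf S-1)G_0v\,\Xi_\varepsilon+O_{\mathfrak H}(\varepsilon^{1/2}).$$
This expression is bounded in $\mathfrak H$, by (5) and $\mathcal R=O(\varepsilon)$. By (18) and (22), it converges weakly to
$$i[r,G_0]\cdot v\Pi\Psi=2G_0^2\,p\cdot v\Pi\Psi .$$

Write $N_\omega=\Theta G$, where $\Theta$ is a continuous function of $G$. On symbols, left multiplication by $\Theta$ acts as $\Theta_y$, and right multiplication by $\bar\Theta$ acts as $\mathsf S\Theta_y\mathsf S$. Both maps are self-adjoint and converge strongly to $(\omega^2+h_0^2)^{-1/2}G_0^{-1}$. So they can be applied to weakly convergent sequences. Hence
$$\liminf\varepsilon^{-1}\|N_\omega\mathcal C\bar N_\omega\|_2^2\ge4\big\|(\omega^2+h_0^2)^{-1}p\cdot v\Pi\Psi\big\|_{\mathfrak H}^2 .\tag{29}$$

**The quartic term.** We claim that
$$\varepsilon^{-1}\|N_\omega\Delta\|_4^4\to\int_{Q_1}\int\frac{|\widehat{v\Psi}(X,p)|^4}{(\omega^2+(p^2-\mu)^2)^2}\,\frac{dp}{(2\pi)^3}\,dX .\tag{30}$$

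The kernel with symbol $\varepsilon vg_\varepsilon$ is $O(\varepsilon^{1/2})$ both in $\|\cdot\|_2$ and, as in (24), in operator norm. So it is $o(\varepsilon^{1/4})$ in $\|\cdot\|_4$. For $\mathcal K$-valued $f$, the kernel with symbol $\varepsilon vf$ has $\|\cdot\|_4\le C\varepsilon^{1/4}\|f\|_4$, by (2). By (21) and density, it therefore suffices to prove (30) when $\Delta$ has symbol $\varepsilon vf$, with $f$ in place of $\Psi$, for a fixed continuous $f$ supported in the interior of $Q_1$.

Let $M$ have symbol $\varepsilon m$, where $m=(\omega^2+h_0^2)^{-1/2}vf$ is Schwartz in $r$. The difference $N_\omega\Delta-M$ is $O(\varepsilon)$ in operator norm and $o(\varepsilon^{-1/2})$ in $\|\cdot\|_2$. So it is $o(\varepsilon^{1/4})$ in $\|\cdot\|_4$. Finally,
$$|(M^*M)(y+s,y)|=\varepsilon^2\Big|\int e^{i\phi}\,\overline{m(X+\varepsilon s,r-s)}\,m(X,r)\,dr\Big| ,$$
where $\phi$ is the flux of $\tilde B$ through the triangle with vertices $y,y+s,y+r$. It tends to zero by (7). Dominated convergence and Plancherel's theorem give (30).

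Sum (29) and (30) over $\omega$, using Fatou's lemma. Together with (10), (26), (27) and (28), this proves (i).

### Step 6. Recovery sequences

The functional $\mathcal E$ is continuous in $H^1$ at fixed flux. By density and a diagonal argument, it suffices to treat smooth $(\Psi,\mathbf A)$. Keep $\mathbf A_\varepsilon=\mathbf A$. If $\Psi=0$, take the normal state and use (26).

Otherwise let $\varphi$ be the pair kernel with symbol $\varepsilon F_\varepsilon$, where
$$F_\varepsilon=\tfrac12(1+\mathsf S)\Psi=\Psi+\varepsilon\,\Xi_\varepsilon,$$
and put $\Delta=v\varphi$. By Taylor's formula, $\Xi_\varepsilon\to\frac i2r\cdot\Pi\Psi$ strongly in $\mathfrak H$. The convergence in (18) is also strong for $G_0v\Psi$. Steps 4 and 5 did not use $\Xi_\varepsilon\perp\mathcal K$. So they apply here, and (27) and (29) become limits with equality.

It remains to control the sum over $\omega$. The functions $v\Xi_\varepsilon(X,\cdot)$ are bounded in Schwartz space, and $|A_y|+|\operatorname{div}A_y|\le C\varepsilon^2w$. Hence $h\Delta$ has symbol $\varepsilon h_0v\Psi+O_{\mathfrak H}(\varepsilon^2)$. Applying $1-\mathsf S$ gives $\|\mathcal C\|_2^2=O(\varepsilon)$. Also $\|\Delta\|_4^4=O(\varepsilon)$. So the terms in (28) are bounded by $C\varepsilon\omega^{-4}$, and dominated convergence gives
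$$\varepsilon^{-1}\Big(J(\Delta)+\tfrac14\|\varphi\|_2^2+\kappa\|B-H\|_2^2-\Omega(0)\Big)\to\mathcal E(\Psi,\mathbf A).$$

Choose $\Gamma_\varepsilon$ with $I_\Delta(\Gamma_\varepsilon)\le J(\Delta)+\varepsilon^2$. By (3),
$$\mathcal E_\varepsilon(\Gamma_\varepsilon,\mathbf A)+\frac1{4\varepsilon}\|\varphi+2v\alpha_\varepsilon\|_2^2\to\mathcal E(\Psi,\mathbf A).$$
By (17), $\mathcal E_\varepsilon$ is bounded below. Hence $\|\varphi+2v\alpha_\varepsilon\|_2^2=O(\varepsilon)$, which implies $\Psi[\Gamma_\varepsilon]\to\Psi$ in $\mathfrak H$. The last display gives $\limsup\mathcal E_\varepsilon\le\mathcal E(\Psi,\mathbf A)$, and (i) gives the reverse inequality. This proves (ii). The remaining assertions follow from (i) and (ii). ∎
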